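# The acyclic edge colouring conjecture holds asymptotically

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fiamčík, and independently Alon, Sudakov and Zaks, conjectured that every graph of maximum degree Δ has a proper edge colouring with Δ+2 colours and no bicoloured cycle. The best established general bound is about 3.142Δ. We prove that Δ+O(Δ/log Δ) colours suffice, even for list colouring. For graphs excluding a fixed bipartite subgraph we obtain a power saving in the error term. The proof extends the cycle-avoiding nibble that Lang and Postle introduced for linear arboricity.

## 1. Introduction

Graphs are finite and simple, and logarithms are natural. A proper edge colouring is *acyclic* if no cycle receives only two colours. Let $a'(G)$ be the least number of colours in an acyclic edge colouring of $G$. Let $a'_{\rm list}(G)$ be the least $K$ such that an acyclic edge colouring can be chosen from any lists of $K$ colours on the edges. If $G$ has maximum degree $\Delta$, then $\Delta\le a'(G)\le a'_{\rm list}(G)$. The Acyclic Edge Colouring Conjecture of Fiamčík [9] and Alon, Sudakov and Zaks [2] states that $a'(G)\le\Delta+2$.

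**Previous results.** Alon, McDiarmid and Reed [1] proved $a'(G)\le64\Delta$. The constant was lowered to 16 by Molloy and Reed [15], to 9.62 by Ndreca, Procacci and Scoppola [17], to 4 by Esperet and Parreau [7], to 3.74 by Giotis et al. [10], and to 3.569 by Fialho, de Lima and Procacci [8]. In 2026 Kirousis, Livieratos and Singh [13] obtained $\lceil3.142(\Delta-1)\rceil+1$.

More is known for restricted classes. The conjecture holds when the girth is at least $C\Delta\log\Delta$ [2]. Bernshteyn [3] proved $a'(G)\le(3+o(1))\Delta$ for graphs excluding a fixed bipartite subgraph. Cai, Perarnau, Reed and Watts [4] proved $a'(G)\le(1+\varepsilon)\Delta$ when the girth and $\Delta$ are large in terms of $\varepsilon$.

A 2008 note, arXiv:0803.1455, states the bound $(1+o(1))\Delta$ for all graphs. The later literature [3, 4, 13] does not treat that bound as established, and we make no use of the note.

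**New results.** We prove the conjecture asymptotically for all graphs.

**Theorem 1.** *If $\Delta$ is sufficiently large, every graph $G$ of maximum degree at most $\Delta$ satisfies*
$$a'(G)\le a'_{\rm list}(G)\le\Delta+\frac{1001\,\Delta}{\log\Delta}.$$

This is the case $\delta=1$ of the following theorem.

**Theorem 2.** *There is $\Delta_0$ such that the following holds for $\Delta\ge\Delta_0$ and $\Delta^{-1/4000}\le\delta\le1$. Suppose that $G$ has maximum degree at most $\Delta$, and that any two distinct vertices are joined by at most $\delta\Delta^2$ paths of length three. Then $a'_{\rm list}(G)\le\Delta+1001\,\delta\Delta/\log\Delta$.*

**Corollary 3.** *Fix $t\ge2$ and put $c=\min\{1/t,1/4000\}$. For large $\Delta$, every $K_{t,t}$-free graph of maximum degree at most $\Delta$ satisfies $a'_{\rm list}(G)\le\Delta+\Delta^{1-c}$.*

Indeed, a $u$–$v$ path of length three is determined by its directed middle edge. By the Kővári–Sós–Turán theorem, $N(u)\cup N(v)$ spans $O_t(\Delta^{2-1/t})$ edges, so Theorem 2 applies.

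We do not prove the exact bound $\Delta+2$.

**Method.** Lang and Postle [14] pair each colour with a twin. During a nibble they delete a colour from a list whenever it would close a cycle with its twin. They control these deletions by counting alternating paths, and they truncate long paths so that the Local Lemma applies.

We apply their idea to all pairs of colours at once. The deletions are then no longer negligible: in our process only a polynomially small fraction of each list survives. We therefore give each edge–colour pair a *guard*, which dies when that pair would close a short bicoloured cycle. Equalising coins, as in [12, 16], make the guards die at a prescribed rate. The main point is that their deaths are almost independent (Lemma 5). This reduces nearly all of the analysis to first-moment counts of alternating paths.

The process is related to conflict-free hypergraph matchings [5, 11], although our forbidden configurations have unbounded size. The only external results used to prove Theorem 2 are Bernstein's inequality and the Lovász Local Lemma.

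## 2. The colouring process

### 2.1. Parameters

Let $G,\Delta,\delta$ be as in Theorem 2. All inequalities are asserted for sufficiently large $\Delta$. Put
$$\varepsilon=\frac{1000\delta}{\log\Delta},\qquad \rho=1-\varepsilon,\qquad K=\lceil\Delta/\rho\rceil,\qquad \ell=2\left\lceil\frac{10\log\Delta}{\varepsilon}\right\rceil,$$
$$z=\lfloor\Delta^{1/200}\rfloor,\quad \eta=z^{-8},\quad T=z^{14},\quad I=T-z^{10},\quad m=z^{24},\quad h=\Delta/z^{3}.$$
Then
$$\Delta/K\le\rho,\qquad z^{200}\le\Delta\le K\le2\Delta,\qquad 1/\varepsilon\le\ell\le z^{1/10},\qquad \rho^{\ell/4-1}\le\Delta^{-2}.\tag{1}$$
Also $K\le\Delta+1001\delta\Delta/\log\Delta$. It therefore suffices to colour $G$ acyclically from given lists $L(e)$ of size exactly $K$.

### 2.2. Atoms, rays and links

An *atom* is a pair $a=(uv,c)$ with $uv\in E(G)$ and $c\in L(uv)$. Its three *resources* are the edge $uv$ and the *slots* $(u,c)$ and $(v,c)$. Each atom $a$ also has its own *guard* $\hat a$, a formal symbol. Edges, slots and guards are called *tokens*, so each atom has four tokens.

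A set of atoms is *proper* if no two of them share a resource. Proper sets are exactly the proper partial colourings from the lists.

A *bicoloured cycle* is a set of atoms colouring a cycle of $G$ alternately with two distinct colours. It is *short* if its length is at most $\ell$. For $d\ne c$, a *$(d,c)$-path from $u$* is a set of atoms colouring a path starting at $u$ with the colours $d,c,d,\dots$ in this order.

For $k\ge4$, an edge lies in at most $\Delta^{k-4}\cdot\delta\Delta^2$ cycles of length $k$. Hence an atom lies in at most $\delta K\Delta^{k-2}$ bicoloured cycles of length $k$. For any atom $a$ and $0\le t\le1$, summing over bicoloured cycles $C\ni a$ and atoms $b\in C\setminus\{a\}$ gives
$$\sum_{(C,b)}(t/K)^{|C|-2}\le\delta K\sum_{k\ge2}(k-1)(\rho t)^{k-2}=\frac{\delta K}{(1-\rho t)^2}.\tag{2}$$

The next three definitions are relative to a proper set $S$.

- The *ray* $R(u,d,c)$ is the longest $(d,c)$-path from $u$ that lies in $S$ and has length at most $\ell$. Every other such path is an initial segment of it.
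- An atom is *open* if neither of its slots belongs to an atom of $S$.
- A *link* at an open atom $a$ is a pair $(C,b)$, where $b\ne a$ is open and $C$ is a short bicoloured cycle with $C\setminus S=\{a,b\}$. In that case $(C,a)$ is a link at $b$.

We often use the following uniqueness property.

**(U)** Let $a=(uv,c)$ and $b$ be distinct open atoms. Let $C$ be a bicoloured cycle of any length, with colours $c,d$, such that $C\setminus S=\{a,b\}$. Since $b$ is open, $C\setminus\{a,b\}$ consists of the maximal $(d,c)$-paths in $S$ from $u$ and from $v$, one of which may be trivial. Thus $a$ and $d$ determine $C$ and $b$.

### 2.3. The process

For $0\le i\le I$ define
$$\alpha_i=1-\frac iT,\qquad \beta_i=1-\frac{\rho i}T,\qquad \gamma_i=\prod_{j<i}\Bigl(1-\frac{2\delta}{T\beta_j^2}\Bigr),\qquad p_i=\frac{1-3\eta}{KT\alpha_i\beta_i^2\gamma_i}.$$
Each token $\tau$ has an intended survival probability $\sigma_i(\tau)$ and death rate $\lambda_i(\tau)$:

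| $\tau$ | $\sigma_i(\tau)$ | $\lambda_i(\tau)$ |
|---|---|---|
| edge | $\alpha_i$ | $1/(T\alpha_i)$ |
| slot | $\beta_i$ | $\rho/(T\beta_i)$ |
| guard | $\gamma_i$ | $2\delta/(T\beta_i^2)$ |

In each case $\sigma_0=1$ and $\sigma_{i+1}=(1-\lambda_i)\sigma_i$. We have $\alpha_i\ge\alpha_I=z^{-4}$ and $\beta_i\ge\varepsilon$. So $\lambda_i\le z^4/T$ for edges, and $\lambda_i\le z^{-13}$ for slots and guards.

Since $\sum_{j<I}1/(T\beta_j^2)\le\int_0^1(1-\rho t)^{-2}dt=1/\varepsilon$, we have $\gamma_i\ge\exp(-3\delta/\varepsilon)=\Delta^{-3/1000}$. Consequently
$$\beta_i^2\gamma_i\ge1/z,\qquad p_i\le z^5/(KT).\tag{3}$$

The state at time $i$ consists of a proper set $S_i$ of *selected* atoms and a set of *live* tokens. Initially $S_0=\emptyset$ and all tokens are alive. An atom is *available* if its four tokens are alive. For every edge $e$, alive or not, put
$$L_i(e)=\{c\in L(e):\text{ both slots and the guard of }(e,c)\text{ are alive at time }i\}.$$

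Each token has a set $\Gamma_i(\tau)$ of *threats*.

- If $\tau$ is an edge or a slot, $\Gamma_i(\tau)$ is the set of available atoms having $\tau$ as a resource.
- If $\tau=\hat a$, it is the set of available atoms $b$ for which some $(C,b)$ is a link at $a$, relative to $S_i$. It is empty if $a$ is not open.

For $i=0,\dots,I-1$, round $i$ leads from time $i$ to time $i+1$. Its random choices are independent given the past.

1. Every atom is *drawn* with probability $p_i$. An atom that is drawn and available is *active*.
2. An active atom is selected if it shares no resource with another active atom.
3. The coin of each live token $\tau$ *fires* with probability
$$\pi_i(\tau)=\max\bigl\{0,\ 1-(1-\lambda_i(\tau))(1-p_i)^{-|\Gamma_i(\tau)|}\bigr\}.$$
4. A live token $\tau$ dies if its coin fires or some member of $\Gamma_i(\tau)$ is drawn.

An active atom kills its own resources. So each $S_i$ is proper, and each atom is active in at most one round. For the same reason, an atom whose slots are alive is open.

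### 2.4. Good states

The state at time $i$ is *good* if the following four conditions hold.

**(G1)** For every vertex $u$ and colour $c$, at most $m$ colours $d$ satisfy $|R(u,d,c)|\ge\ell/2$. Moreover, each vertex $x\ne u$ lies on $R(u,d,c)$ for at most $2m$ colours $d$.

**(G2)** For every edge $e$,
$$(1-8z^{-26})^iK\beta_i^2\gamma_i\le|L_i(e)|\le(1+2\eta)K\beta_i^2\gamma_i.$$

**(G3)** For every token $\tau$, $\ p_i|\Gamma_i(\tau)|\le\lambda_i(\tau)$.

**(G4)** For distinct tokens $\tau,\tau'$, $\ |\Gamma_i(\tau)\cap\Gamma_i(\tau')|\le z^{50}$.

Note that $(1-8z^{-26})^i\ge1-2\eta$.

Consider a live token in a good state, and omit subscripts. By (G3), $(1-p)^{|\Gamma|}\ge1-\lambda$. Using also $(1-p)^{-|\Gamma|}\ge1+p|\Gamma|$, we get
$$(1-\pi)(1-p)^{|\Gamma|}=1-\lambda,\qquad \pi+p|\Gamma|\le\lambda+\lambda^2.\tag{4}$$
For a live edge $e$ we have $|\Gamma_i(e)|=|L_i(e)|$, so (G2) gives $p|\Gamma|\ge(1-5\eta)\lambda$. Therefore
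$$\pi_i(e)\le5\eta\lambda+\lambda^2\le\kappa:=6z^{-4}/T.\tag{5}$$

**Lemma 4.** *Suppose that (G1) holds and $a$ is open. Then each token belongs to an atom of $C\setminus\{a\}$ for at most $4m$ links $(C,b)$ at $a$.*

*Proof.* Write $a=(uv,c)$. By (U) and (G1), a vertex outside $\{u,v\}$ lies on $C$ for at most $4m$ links. Every atom of $C\setminus\{a\}$ has an endpoint outside $\{u,v\}$. This deals with all tokens except slots at $u$ or $v$. Such a slot determines the second colour of $C$, and hence the link. ∎

## 3. Three tools

In Sections 3–5 we assume
$$|V(G)|\le\exp(z^{14.2}).\tag{6}$$
Section 6 removes this assumption. Call an event *negligible* if its probability is at most $\exp(-z^{15})$. The number of negligible events we discard will be bounded by a fixed polynomial in $|V(G)|$ and $\Delta$. Their union therefore has probability at most $\exp(-z^{15}/2)$.

Let $\mathcal G_j$ be the event that the states at times $0,\dots,j-1$ are good. Thus $\mathcal G_0$ always holds.

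### 3.1. Certificates

A *certificate for time $j$* is a set of conditions of the following kinds, with at most one condition of the first kind for each token.

| Condition | Weight | Token involved |
|---|---|---|
| $\tau$ is alive at time $i$, where $i\le j$ | $\sigma_i(\tau)$ | $\tau$ |
| $a$ is drawn in round $i$, where $i<j$ | $p_i$ | $\hat a$ |
| the coin of the edge $f$ fires in round $i$, where $i<j$ | $\kappa$ | $f$ |

The *weight* $w(W)$ of a certificate $W$ is the product of the weights of its conditions.

**Lemma 5.** *If a certificate $W$ for time $j$ has at most $z^{25}$ conditions, then $\mathbb P(W\text{ holds and }\mathcal G_j)\le2w(W)$.*

*Proof.* For $i<j$, let $\mathcal T_i$ be the set of tokens that $W$ requires to be alive at some time after $i$. Let $E_i$ be the event that these tokens are alive at time $i+1$, and that the draws and firings required in round $i$ occur. Then $W$ holds exactly when all the $E_i$ do.

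Condition on a history up to time $i$ that ends in a good state. The event $E_i$ is impossible if a token of $\mathcal T_i$ is already dead, or if a required draw or firing would kill one. Otherwise the required draws and firings are independent of the survival of $\mathcal T_i$. By (5), their joint probability is at most the product of their weights.

By (G4),
$$\Bigl|\bigcup_{\tau\in\mathcal T_i}\Gamma_i(\tau)\Bigr|\ge\sum_{\tau\in\mathcal T_i}|\Gamma_i(\tau)|-z^{100}.$$
So by (4), the probability that all of $\mathcal T_i$ survives is
$$(1-p_i)^{|\bigcup\Gamma_i(\tau)|}\prod_{\tau\in\mathcal T_i}(1-\pi_i(\tau))\le(1-p_i)^{-z^{100}}\prod_{\tau\in\mathcal T_i}(1-\lambda_i(\tau)).$$
Multiplying these conditional bounds over $i<j$ and using (3) gives at most $w(W)\exp(2z^{105}/K)\le2w(W)$. ∎

A family of certificates *covers* an event if some member holds whenever the event occurs.

If $a$ is selected in round $i$, then its four tokens are alive at time $i$ and it is drawn in round $i$. These five conditions have weight $p_i\alpha_i\beta_i^2\gamma_i\le1/(KT)$. Distinct atoms of a proper set have no token in common. By listing the possible rounds of selection, we obtain the following.

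**(S)** For a proper set $P$, the event $P\subseteq S_j$ is covered by certificates of total weight at most $(j/(KT))^{|P|}\le K^{-|P|}$. Each has $5|P|$ conditions and involves only tokens of atoms of $P$.

A *tie* is a pair of atoms selected in the same round. Suppose that we additionally require a tie within a given subset of $P$ of size at most $\ell$. Then there are at most $\ell^2T^{|P|-1}$ choices of rounds, so the total weight is at most $(\ell^2/T)K^{-|P|}$.

### 3.2. An upper tail bound

Families of certificates are indexed families, so repetitions are allowed. A family is *$D$-thin* if each token is involved in at most $D$ of its members. The next lemma is a variant of the disjointness argument of Erdős and Tetali [6].

**Lemma 6.** *Fix $D\ge1$, $\mu>0$, and a family of certificates for time $j$ of total weight at most $\mu$, each with at most $z$ conditions. Outside a negligible event, $\mathcal G_j$ implies that every $D$-thin subfamily whose members all hold has size at most $(1+\eta)\mu+zmD$.*

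*Proof.* Let $X$ count the ordered $m$-tuples of members that all hold and involve pairwise disjoint sets of tokens. The union of such a tuple is a certificate with at most $z^{25}$ conditions, and its weight is the product of the $m$ weights. By Lemma 5, $\mathbb E[X\mathbf 1_{\mathcal G_j}]\le2\mu^m$.

Suppose a larger subfamily exists, and choose a tuple from it one member at a time. Each choice excludes at most $zD$ members, so $X\ge((1+\eta)\mu)^m$. By Markov's inequality, this occurs together with $\mathcal G_j$ with probability at most $2(1+\eta)^{-m}\le\exp(-z^{15})$. ∎

The family must be fixed in advance, but the thin subfamily may depend on the outcome. In every application each certificate has $O(\ell)\le z$ conditions.

### 3.3. Counting alternating paths

Fix a proper set $A$, and call a colour *new* if $A$ does not use it. For an atom $b$ put
$$w_A(b)=\begin{cases}1&\text{if }b\in A,\\0&\text{if }b\notin A\text{ shares a resource with an atom of }A,\\1/K&\text{otherwise.}\end{cases}$$
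Let $w_A(P)=\prod_{b\in P}w_A(b)$. If $A\cup P$ is proper, then $K^{-|A\cup P|}=K^{-|A|}w_A(P)$.

The following lemma is a weighted form of Lang and Postle's count of "suspicious paths".

**Lemma 7.** *Fix a vertex $u$, a colour $c$ and $k\ge1$. The total $w_A$-weight of the $(d,c)$-paths of length $k$ from $u$ is at most:*

*(a) $1$, for fixed $d$;*

*(b) $1/\Delta$, if $k\ge\ell/2$ and we sum over all $d$ for which $c$ or $d$ is new;*

*(c) $1/K$, for fixed $d$ and a fixed last vertex, if a new colour occurs on the paths;*

*(d) $1$, for odd $k$ and a fixed last vertex, if we sum over all new $d$.*

*Proof.* The atoms with a given resource have total weight at most $1$. An atom with a new colour has weight at most $1/K$, so for a slot with a new colour the total is at most $\rho$. Building the path one atom at a time gives (a).

When $d$ is free, the choices of the first atom have total weight at most $\Delta$, and this atom determines $d$. In (b), at least $\ell/4-1$ later steps use a new colour. The total is therefore at most $\Delta\rho^{\ell/4-1}\le1/\Delta$.

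For (c), fix a position carrying a new colour and build the path towards that position from both ends. Each side contributes at most $1$. The remaining atom is then determined and has weight at most $1/K$.

In (d), if $k=1$ then all the atoms lie on one edge. If $k\ge3$, choose the first atom and apply (c) to the rest. This gives at most $\Delta/K\le1$. ∎

## 4. The process stays good

**Proposition 8.** *Assume (6). Outside polynomially many negligible events, the states at all times $0,\dots,I$ are good.*

*Proof.* Fix $0\le j\le I$. We show that, outside negligible events, $\mathcal G_j$ implies (G1)–(G4) at time $j$. We prove these in order, so Lemma 4 is available at time $j$ once (G1) is proved.

**(G1).** Fix distinct vertices $u,y$ and a colour $c$. Consider tuples $(P_1,\dots,P_m)$ with proper union, where $P_s$ is a $(d_s,c)$-path from $u$ to $y$ of odd length at most $\ell$, and the colours $d_s$ are distinct. The colour $d_s$ is new relative to $P_1\cup\dots\cup P_{s-1}$. Repeated use of Lemma 7(d) gives
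$$\sum K^{-|P_1\cup\dots\cup P_m|}\le\ell^m.$$
If $S_j$ contains such a path for $m$ different colours, then it contains at least $m!$ such tuples. By (S), Lemma 5 and Markov's inequality, this occurs together with $\mathcal G_j$ with probability at most $2\ell^m/m!$. This is negligible, and we discard it for all $u,y,c$.

A ray $R(u,d,c)$ through $x\ne u$ has an initial segment of odd length ending either at $x$ or at the unique vertex joined to $x$ in colour $c$. So there are at most $2m$ such colours $d$.

The same argument applies to paths of length $\ell/2$ with no prescribed last vertex, using Lemma 7(b). This proves the other assertion of (G1).

**(G2), upper bound.** For each $c\in L(e)$, take the certificate saying that the slots and guard of $(e,c)$ are alive at time $j$. This family is $1$-thin and has weight $\mu=K\beta_j^2\gamma_j\ge K/z$. Since $zm\le\eta\mu$, Lemma 6 gives the bound.

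**(G2), lower bound.** This is clear for $j=0$. For $j=i+1$, condition on a history ending in a good state at time $i$. Put $N=|L_i(e)|$, so $N\ge K/(2z)$. Let $\mathcal T$ consist of the $3N$ slots and guards of the atoms $(e,c)$ with $c\in L_i(e)$. The number of colours lost in round $i$ is at most
$$Y=\sum_{\tau\in\mathcal T}\mathbf 1[\text{the coin of }\tau\text{ fires}]+\sum_b n_b\,\mathbf 1[b\text{ is drawn}],$$
where $n_b=|\{\tau\in\mathcal T:b\in\Gamma_i(\tau)\}|$.

An atom $b$ threatens at most two slots. If it threatens $\hat a$, where $a$ lies on $e$, then there is a link $(C,a)$ at $b$. Lemma 4, applied to $b$ and the token $e$, gives $n_b\le4m+2$. Thus $Y$ is a sum of independent variables with values in $[0,5m]$.

Let $\Lambda\le3z^{-13}$ be the sum of the death rates of two slots and one guard. By (4), $\mathbb EY\le N(\Lambda+3z^{-26})\le N$. For such a sum, Bernstein's inequality gives
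$$\mathbb P(Y>\mathbb EY+x)\le\exp\left(-\frac{x^2}{10m(\mathbb EY+x)}\right).$$
For $x=z^{-26}N$ this is at most $\exp(-Nz^{-76}/20)$, which is negligible.

The ratio $q=\beta_{i+1}^2\gamma_{i+1}/(\beta_i^2\gamma_i)$ satisfies $7/8\le q\le1-\Lambda+3z^{-26}$. Hence
$$|L_{i+1}(e)|\ge N(1-\Lambda-4z^{-26})\ge N(q-7z^{-26})\ge Nq(1-8z^{-26}),$$
as required.

**(G3).** For an edge $e$, this follows from $|\Gamma_j(e)|\le|L_j(e)|$ and (G2).

A slot $\tau$ belongs to at most $\Delta\le\rho K$ atoms. For each of them, take the certificate saying that its other three tokens are alive at time $j$. This family is $1$-thin and has weight at most $\mu=\rho K\alpha_j\beta_j\gamma_j$, where $\mu\ge Kz^{-6}$. Lemma 6 gives $|\Gamma_j(\tau)|\le(1+2\eta)\mu$. Hence $p_j|\Gamma_j(\tau)|\le\rho/(T\beta_j)$.

For a guard $\hat a$, consider all short bicoloured cycles $C\ni a$ and all $b\in C\setminus\{a\}$. Take the certificates from (S) for $C\setminus\{a,b\}\subseteq S_j$, and add the conditions that the four tokens of $b$ are alive at time $j$. By (2) with $t=j/T$, the total weight is at most
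$$\frac{\delta K}{\beta_j^2}\cdot\alpha_j\beta_j^2\gamma_j=\delta K\alpha_j\gamma_j=:\mu,\qquad\text{and }\ \mu\ge Kz^{-6}.$$
For each $b\in\Gamma_j(\hat a)$, choose a link $(C,b)$ at $a$ and a corresponding certificate that holds. By Lemma 4 this subfamily is $4m$-thin. Lemma 6 gives $|\Gamma_j(\hat a)|\le2\mu$. Hence $p_j|\Gamma_j(\hat a)|\le2\delta/(T\beta_j^2)$.

**(G4).** Two distinct resources belong to at most one common atom. A guard and a resource have at most $4m$ common threats, by Lemma 4. It remains to consider the guards of distinct open atoms $a,a'$, with colours $c,c'$.

For each common threat $b$, choose links $(C,b)$ at $a$ and $(C',b)$ at $a'$. Let their colour pairs be $\{c,d\}$ and $\{c',d'\}$. Both pairs contain the colour of $b$. The pairs are different, by (U) applied at $b$. Also by (U), at most two threats have $d=c'$ or $d'=c$. Every other common threat is of one of two types:

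- Type I: $c=c'$, $d\ne d'$, and $b$ has colour $c$.
- Type II: $c\ne c'$, $d=d'$, and $b$ has colour $d$.

Now consider, independently of the process, all triples $(C,C',b)$ of these two types, where $C\ni a,b$ and $C'\ni a',b$ are short bicoloured cycles. Put $A=C\setminus\{a,b\}$ and $A'=C'\setminus\{a',b\}$, and keep only the triples for which $A\cup A'$ is proper.

Fix $(C,b)$. The set $A'$ consists of two disjoint paths from the ends of $a'$ to the ends of $b$. There are at most $2\ell^2$ choices for their lengths and for the pairing of the ends. For each choice, the sum of $w_A(A')$ is at most $1/K$:

- In Type I, both paths have odd length and $d'$ is new. Apply Lemma 7(d) to the first path, which fixes $d'$, and Lemma 7(c) to the second.
- In Type II, both colours are fixed and both lengths are even. At least one path is nontrivial, and it contains the new colour $c'$. Apply Lemma 7(c) to that path. The other contributes at most $1$, by Lemma 7(a) or because it is trivial.

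By (2), the sum of $K^{-|A|}$ over $(C,b)$ is at most $K/\varepsilon^2$. So the certificates from (S) for the events $A\cup A'\subseteq S_j$ have total weight at most $2\ell^2/\varepsilon^2\le z$.

The common threats of Types I and II give a subfamily whose members hold. It is $8m$-thin by Lemma 4. By Lemma 6, the number of common threats is at most $2+2z+8zm^2\le z^{50}$. ∎

## 5. The uncoloured edges

From now on $S=S_I$, and rays, links and openness refer to $S$ unless stated otherwise. The set $S$ may still contain bicoloured cycles that are long or contain a tie. We remove these first.

A *flaw* of an atom $a=(uv,c)$ is a $(d,c)$-path $F\subseteq S$ from $u$ or from $v$, for some $d\ne c$, such that either

- $F$ has length exactly $\ell$, or
- $F$ joins $u$ and $v$, has odd length between $3$ and $\ell$, and contains a tie.

Note that $a\notin F$. An atom is *spoiled* if it has a flaw. Let $\Phi$ be the set of unspoiled atoms of $S$, and let $H$ be the set of edges not coloured by $\Phi$. Put
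$$L^*(e)=\{c\in L_I(e):(e,c)\text{ is not spoiled}\}.$$

**Lemma 9.** *For every outcome of the process and every bicoloured cycle $C$:*

*(i) $C\not\subseteq\Phi$;*

*(ii) if $a=(e,c)\in C$ and $C\setminus\{a\}\subseteq S$, then $c\notin L^*(e)$.*

*Proof.* Suppose that $a\in C$ is unspoiled and $C\setminus\{a\}\subseteq S$. Then $C$ is short and $C\setminus\{a\}$ has no tie. Let $b$ be the last atom of $C\setminus\{a\}$ to be selected, say in round $i$. If both slots of $a$ are alive at time $i$, then $(C,b)$ is a link at $a$ at that time, so $b\in\Gamma_i(\hat a)$. In either case, a slot or the guard of $a$ is dead at time $i+1$. This proves (ii).

Suppose that $C\subseteq\Phi$. Then $C$ is short. It has no tie, since an atom of $C$ outside a tied pair would be spoiled. Apply the previous paragraph to the last selected atom $a$ of $C$. It shows that $a$ was not available when it was selected, a contradiction. ∎

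**Proposition 10.** *Assume (6). With probability at least $1-\exp(-z^{15}/2)$, the following hold at every vertex $v$.*

*(F1) Every edge $e$ at $v$ has $|L^*(e)|\ge\Delta/(2z)$.*

*(F2) At most $h$ edges of $H$ are incident with $v$.*

*(F3) Every open atom on an edge at $v$ has at most $h$ links $(C,b)$ with $b$ on an edge of $H$.*

*(F4) For every colour $c$, at most $m$ colours $d$ satisfy $|R(v,d,c)|\ge\ell/2$.*

*Proof.* By Proposition 8 we may assume that all states are good. This gives (F4). We may also assume that in each round, each resource belongs to at most $m$ drawn atoms. For a given round $i$ and resource, this fails with probability at most $(Kp_i)^m\le z^{-9m}$, which is negligible.

**The weight of flaws.** Let $A$ be a proper set using at most two colours. Let $a=(uv,c)$ be an atom whose colour is new relative to $A$.

By Lemma 7(b), the possible flaws of length $\ell$ have total $w_A$-weight at most $2/\Delta$. For each odd length, the $(d,c)$-paths from $u$ to $v$ have total weight at most $3$. Here we use Lemma 7(d) for new $d$, and Lemma 7(a) for the colours of $A$. Requiring a tie contributes a factor $\ell^2/T$.

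So the event "$A\subseteq S$ and $a$ is spoiled" is covered by certificates of total weight at most
$$K^{-|A|}\left(\frac2\Delta+\frac{3\ell^3}T\right)\le z^{-13}K^{-|A|}.\tag{7}$$
If we also require $a\in S$, the bound gains a further factor $1/K$, because $a$ lies neither in $A$ nor in its own flaw.

**Proof of (F1).** Let $e=uv$. By (7) with $A=\emptyset$, the certificates for the $K$ atoms on $e$ to be spoiled have total weight at most $Kz^{-13}$. Choose one flaw, with its certificate, for each spoiled atom on $e$. We claim that this subfamily is $(6m+1)$-thin.

A token belongs to at most one selected atom. Let this atom have colour $g$. If it lies in the chosen flaw of $(e,c)$, then either $c=g$ or the flaw is a $(g,c)$-path.

Consider such $(g,c)$-paths starting at $u$. They all have the same first edge $ux$, and the rest of each is an initial segment of $R(x,c,g)$. This ray has length at least $\ell/2$, or it contains $v$ with $v\ne x$. By (G1) there are at most $3m$ such colours $c$. The same holds for flaws starting at $v$, which proves the claim.

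By Lemma 6, at most $h$ atoms on $e$ are spoiled. By (G2) and (3),
$$|L^*(e)|\ge(1-2\eta)K/z-h\ge\Delta/(2z).$$

**Proof of (F2) and (F3).** We treat these together. In each case we fix a family of pairs $(A,f)$, called *probes*.

- For (F2), take $(\emptyset,f)$ for each edge $f$ at $v$. All these probes are called *realised*.
- For (F3), fix an atom $a$. For each short bicoloured cycle $C\ni a$ and each $b\in C\setminus\{a\}$, take $A=C\setminus\{a,b\}$ and let $f$ be the edge of $b$. This probe is *realised* if $a$ is open and $(C,b)$ is a link at $a$.

In both cases $\sum K^{-|A|}\le K/\varepsilon^2$, using (2) in the second case. Also $f$ is not the edge of any atom of $A$. We must show that at most $h$ realised probes have $f\in H$.

Every $f\in H$ has at least one of the following *reasons* for being in $H$.

1. The token $f$ is alive at time $I$.
2. The coin of $f$ fired in some round.
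3. In some round, an atom on $f$ and another atom sharing a resource with it were both active.
4. An atom on $f$ was selected and has a flaw.

For each probe, we combine the certificates for $A\subseteq S$ with certificates for a reason. Their total weight is at most $K^{-|A|}$ times the sum of the following four factors.

- Reason 1 gives $\alpha_I=z^{-4}$.
- Reason 2 gives at most $T\kappa=6z^{-4}$.
- For reason 3 we record only that the two atoms were drawn in that round. Neither is ever selected, so we need only consider atoms outside $A$. By (3), the factor is at most $T\cdot K\cdot3K\cdot(z^5/(KT))^2=3z^{-4}$.
- For reason 4 we need only consider atoms on $f$ whose colour is new relative to $A$. Indeed, for a realised probe in (F3), the selected colour of $f$ differs from that of $b$, since $b$ is open. It also differs from the other colour of $C$, since $b$ has a selected neighbour on $C$. By (7) and the sentence after it, the factor is at most $K\cdot K^{-1}z^{-13}$.

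The whole family therefore has weight at most $\mu=11z^{-4}K/\varepsilon^2$.

Now choose one reason for every $f\in H$. We claim that each token is involved in the chosen reasons of at most $zm$ edges.

Reasons 1 and 2 involve only $f$ itself. Reason 3 involves the guards of two active atoms. An atom is active in at most one round, and in that round at most $3m$ drawn atoms share a resource with it, itself included. So a guard is involved in reason 3 for at most $3m$ edges.

A token involved in reason 4 belongs to a unique selected atom $s=(xy,g)$. The atom on $f$ and its flaw lie in the component of $s$ in the subgraph that $S$ colours with $g$ and some other colour $g'$. This component is a path or a cycle, and $f$ is within $\ell$ steps of $s$ along it. Either the component is a short cycle, or it has more than $\ell$ edges. In the first case $y$ lies on $R(x,g',g)$. In the second, one of $R(x,g',g)$ and $R(y,g',g)$ has length at least $\ell/2$. By (G1) there are at most $4m$ choices of $g'$, and hence at most $4m(2\ell+1)$ choices of $f$.

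Since $1+3m+4m(2\ell+1)\le zm$, the claim follows.

By Lemma 4, each edge occurs as $f$ in at most $4m$ realised probes. Likewise, each token belongs to an atom of $A$ in at most $4m$ realised probes. Both statements are trivial for (F2). So the realised probes with $f\in H$ give a $D$-thin subfamily of certificates that hold, where $D=4m+4m\cdot zm\le z^{50}$. By Lemma 6 and (1), their number is at most $2\mu+z^{75}\le h$. ∎

## 6. Graphs of arbitrary order

We now drop assumption (6). We use the Local Lemma in the following form [16]. If each of finitely many events has probability at most $p$ and is mutually independent of all but at most $d\ge1$ of the others, and $4pd\le1$, then with positive probability none of them occurs.

Run the process on $G$ using independent uniform random variables, one for each atom and round and one for each token and round. Let $B_v$ be the event that one of (F1)–(F4) fails at $v$.

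The process is local. The outcome of a round for the atoms and tokens at a vertex is determined by the graph, the lists, the previous state and that round's variables within distance $2\ell$. The event $B_v$ is determined by the final state, including the rounds of selection, within distance $4\ell$ of $v$. Hence $B_v$ is determined by the lists and variables on the subgraph $G_v$ induced by the ball of radius $r=3\ell T$ around $v$.

In particular, $B_v$ has the same probability when the process is run on $G_v$ with the same parameters. The graph $G_v$ inherits the hypotheses of Theorem 2, and it has at most $\Delta^{r+1}\le\exp(z^{14.2})$ vertices. Proposition 10 gives $\mathbb P(B_v)\le\exp(-z^{15}/2)$.

The event $B_v$ is mutually independent of the events $B_u$ with $\operatorname{dist}(u,v)>2r$. There are at most $\Delta^{2r+1}\le\exp(2z^{14.2})$ other vertices $u$. By the Local Lemma, some outcome satisfies (F1)–(F4) at every vertex. Fix such an outcome.

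## 7. Completing the colouring

A *candidate* is an atom $(e,c)$ with $e\in H$ and $c\in L^*(e)$. Every candidate is open. An *obstruction* is a set of candidates which is either

- a pair sharing a slot, or
- equal to $C\setminus\Phi$ for some bicoloured cycle $C$.

The atoms of an obstruction lie on distinct edges. By Lemma 9, every obstruction has at least two atoms. If we choose one candidate on each edge of $H$ so that no obstruction is fully chosen, then together with $\Phi$ we obtain an acyclic edge colouring from the lists.

Fix a candidate $a=(uv,c)$. We count the obstructions containing it.

**Obstructions of size two.** By (F2), at most $2h$ candidates share a slot with $a$. If $C\setminus\Phi=\{a,b\}$ is an obstruction, then also $C\setminus S=\{a,b\}$. By (F3), at most $h$ such cycles are short. If $C$ is not short and its second colour is $d$, then $R(u,d,c)$ or $R(v,d,c)$ has length at least $\ell/2$. By (F4) and (U), there are at most $2m$ such cycles. The total is at most $3h+2m\le4h$.

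**Obstructions of size $k+1$, where $k\ge2$.** First fix the second colour $d$ of $C$, and traverse $C$ from $u$ away from $v$. At each vertex the colour of the next atom is known. If $\Phi$ has an atom of that colour at the vertex, it must be the next atom, because candidates are open. Otherwise the next atom is a candidate on one of at most $h$ edges.

After $k-1$ such choices the last candidate is determined, since its far end is found by following $\Phi$ from $v$. So there are at most $h^{k-1}$ cycles for each $d$.

If the first atom of the traversal is in $\Phi$, there are at most $\Delta$ choices of $d$. If it is a candidate, choose its edge first and then choose $d$ from that edge's list, in at most $K$ ways. The total is at most $(\Delta+K)h^{k-1}\le3\Delta h^{k-1}$.

Put $\nu=\Delta/(4z)$, so that $h/\nu=4/z^2$. Summing over the obstructions $O$ containing $a$,
$$\sum_{O\ni a}\nu^{-(|O|-1)}\le\frac{16}{z^2}+12z\sum_{k\ge2}\Bigl(\frac4{z^2}\Bigr)^{k-1}\le\frac12.\tag{8}$$

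We finish with the counting argument of Rosenfeld [18], in the form used by Wanless and Wood [19]. For $X\subseteq H$, let $Z(X)$ be the number of obstruction-free choices of one candidate on each edge of $X$. Thus $Z(\emptyset)=1$. We prove by induction on $|X|$ that
$$Z(X)\ge\nu\,Z(X\setminus\{e\})\qquad\text{for all }e\in X.$$

There are $|L^*(e)|\,Z(X\setminus\{e\})$ ways to extend an obstruction-free choice on $X\setminus\{e\}$ by a candidate $a$ on $e$. A failed extension contains an obstruction $O\ni a$ whose edge set $E(O)$ lies in $X$. By the induction hypothesis, the number of failed extensions containing a given $O$ is at most
$$Z(X\setminus E(O))\le\nu^{-(|O|-1)}Z(X\setminus\{e\}).$$
Summing over $a$ and $O$, and using (8) and (F1), we get
$$Z(X)\ge\tfrac12|L^*(e)|\,Z(X\setminus\{e\})\ge\nu\,Z(X\setminus\{e\}).$$

Hence $Z(H)>0$, and $G$ has an acyclic edge colouring from the lists $L(e)$. This proves Theorem 2, and with it Theorem 1 and Corollary 3. ∎
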